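# A finiteness theorem for Nichols algebras over finite groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let V be a simple complex Yetter–Drinfeld module over a finite group, and suppose its support generates the group. We prove that if the Nichols algebra of V is finite-dimensional, then dim V is bounded by an absolute constant. The proof combines the subgroup method that Carnovale and Costantini used for Suzuki and Ree groups with a new obstruction coming from braid group orbits. We also show that the Hilbert series of every finite-dimensional Nichols algebra over a finite group is a product of cyclotomic polynomials. Finally, we complete the proof that finite-dimensional pointed Hopf algebras over non-abelian finite simple groups are group algebras.

## 1. Introduction

We work over ℂ. A Yetter–Drinfeld module over a finite group G is a G-module V = ⊕ V_g with aV_g = V_{aga⁻¹}. Its braiding is c(v⊗w) = gw⊗v for v ∈ V_g.

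We say that V is *of finite type* if its Nichols algebra 𝔅(V) is finite-dimensional. We say that V is *elementary* if it is simple and its support generates G. Finding the modules of finite type is the central step in classifying pointed Hopf algebras [AC, Question 1.1]. By work of Heckenberger and Vendramin [H, HV], the elementary case is the one that remains.

### Previous results

The known elementary modules of finite type have dimension at most 10. The best general results are these.

- Heckenberger, Meir and Vendramin [HMV] classified those of prime dimension.
- Andruskiewitsch, Heckenberger and Vendramin [AHV] classified them when the solvable radical of G properly contains the hypercentre. This covers solvable groups.
- Andruskiewitsch, Angiono, Heckenberger, Lentner, Reiher and Vendramin [A+] excluded the transpositions in Sym(n) for n ≥ 6.
- Most conjugacy classes of simple groups have been excluded [AFGV1, AFGV2, ACG, CC, AC].

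Infinitely many possible supports remained. They include p-cycles in Alt(p), irreducible classes in PSL_n(q) with n prime, the semisimple "kthulhu" classes of [CC], and many classes of outer automorphisms. To my knowledge, no bound on dim V was known.

### New results

**Theorem A.** There is an absolute constant C such that dim V ≤ C for every elementary module V of finite type over any finite group. In particular, only finitely many racks occur as supports of such modules.

The proof uses the classification of finite simple groups. It does not give a value for C.

**Theorem B.** Let V be any module of finite type over a finite group G, and let a ∈ G. Then all roots of the polynomial Σ_n tr(a | 𝔅ⁿ(V)) tⁿ are roots of unity. In particular, the Hilbert series of 𝔅(V) is a product of cyclotomic polynomials.

This factorisation had been observed in the known examples, and Lentner and Lochmann [LL] raised the problem of explaining it.

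**Theorem C.** A finite-dimensional pointed Hopf algebra whose group of group-likes is non-abelian simple is a group algebra.

By [AC], this was still open for PSL₂(q) with q ≡ 3 mod 4, for the Steinberg groups, and for Fi₂₂, the Baby Monster and the Monster.

### Method

Carnovale and Costantini [CC] test a conjugacy class against the subgroups that meet it. The semisimple classes that survive lie in tori with a single maximal overgroup. We carry out such a reduction for arbitrary automorphisms of simple groups.

The surviving classes cannot be excluded through subgroups. However, their products are well distributed, and this contradicts a new inequality, (3.3) below.

Section 2 uses the trace formula of Larson and Radford [LR]. The identity in the proof of Proposition 3.1 goes back to [DKKT]. Braid orbits were used to count cubic relations in [HLV].

## 2. A twisted adjoint action

Let B = 𝔅(V) be finite-dimensional. Its top component is a line B^N = ℂΛ, and every non-zero left ideal contains Λ [HS, §4.4].

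Let H = B#ℂG, with coproduct Δh = h₁⊗h₂ and antipode 𝒮. Then Δ(B) ⊂ H⊗B. For v ∈ V_g we have Δv = v⊗1 + g⊗v and 𝒮⁻¹v = −vg⁻¹.

Choose λ ∈ H* with λ(Λ) = 1 that vanishes in degrees below N. Since Λ annihilates elements of positive degree, every b ∈ B satisfies

Δ(Λ)(𝒮⁻¹b ⊗ 1) = Δ(Λ𝒮⁻¹(b₂))(1⊗b₁) = Δ(Λ)(1⊗b).

Applying λ⊗id gives λ(Λ₁𝒮⁻¹b)Λ₂ = b. Hence every linear map f: B → B satisfies

(2.1)  tr f = λ(Λ₁ 𝒮⁻¹(fΛ₂)).

For t ∈ ℂ, define a left action of H on itself by h▷m = h₁ m 𝒮⁻¹(t^{deg}h₂). For v ∈ V_g this reads

(2.2)  v▷m = vm − t·gmvg⁻¹.

Grade the algebra H by G, placing B_g·a in degree ga. By (2.2), Λ▷a has the same G-degree as Λa, so it is a multiple of Λa. Apply (2.1) to f = t^{deg}∘a. This gives

(2.3)  Λ▷a = (Σ_n tr(a | Bⁿ) tⁿ) Λa.

**Proof of Theorem B.** On the degree j part V^{⊗j}⊗ℂG of T(V)#ℂG, define A_j(vm) = gmvg⁻¹ for v ∈ V_g. This map is invertible.

Choose a finite G-stable spanning set of homogeneous vectors in V. Then A_j permutes the corresponding pure tensors, so it has finite order.

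By (2.2), the map ba ↦ b▷a on B^N⊗ℂG is induced by

(1 − tA_N)(1 ⊗ (1 − tA_{N−1})) ⋯ (1^{⊗(N−1)} ⊗ (1 − tA₁)).

If t is not a root of unity, this operator is invertible. The induced map is then surjective, so the scalar in (2.3) is non-zero. ∎

Write c_i for the braiding in positions i and i+1, and 𝔖_r for the quantum symmetriser. Thus B^r = V^{⊗r}/ker 𝔖_r. If V is simple, each x in its support acts on V_x by one and the same scalar, which we call **κ**.

**Proposition 2.1.** If V is simple and of finite type, then for every r ≥ 1,

V^{⊗r} = ker 𝔖_r + (1 − κ c_{r−1}⋯c₁)V^{⊗r}.

*Proof.* Take t = 1. By (2.2), b ↦ b▷1 is a graded map B → B, and its kernel is a left ideal. By (2.3), Λ▷1 = (dim B)Λ ≠ 0. So the map is bijective, and B^r is spanned by V▷B^{r−1}. Finally, gmvg⁻¹ = κ(g·m)v for m ∈ B and v ∈ V_g. ∎

## 3. Braid orbits

In this section V is simple and of finite type, X is its support, and d = dim V_x. Put

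δ_j = c₁⋯c_{j−1} (with δ₁ = 1),  γ_j = c₁δ_j,  τ_j = δ_j^j = γ_j^{j−1}.

The braid group acts on X^r, with c_i replacing (x_i, x_{i+1}) by (x_i x_{i+1} x_i⁻¹, x_i). With h = x₁⋯x_j, we have

(3.1)  δ_j(x₁,…,x_j) = (hx_jh⁻¹, x₁,…,x_{j−1}),  γ_j(x₁,…,x_j) = (∗, hx_jh⁻¹, x₂,…,x_{j−1}).

On V_{x₁}⊗⋯⊗V_{x_j}, the map κδ_j sends v₁⊗⋯⊗v_j to hv_j⊗v₁⊗⋯⊗v_{j−1}. Therefore

(3.2)  κ^j τ_j acts as h on the first j tensor factors.

In particular, δ_j and γ_j have finite order.

**Proposition 3.1.** Let E be a direct summand of V^{⊗r} as a braid group module. Write f(β) for the dimension of the fixed space of β on E. Then

(3.3)  f(κδ_r) ≤ dim(E ∩ ker 𝔖_r) ≤ Σ_{j=2}^r (r−j+1)(f(γ_j) − f(δ_j)).

*Proof.* The first inequality follows from Proposition 2.1, since c_{r−1}⋯c₁ is conjugate to δ_r.

For the second, let U_j = δ₁ + ⋯ + δ_j. The braid relations give δ_iδ_j = γ_jδ_{i−1} for 2 ≤ i ≤ j. Hence

U_j(1 − δ_j) = (1 − γ_j)U_{j−1}.

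Replace each c_i by tc_i, take determinants on E, and compare orders of vanishing at t = 1. We find that det U_j(t) vanishes to order Σ_{i=2}^j (f(γ_i) − f(δ_i)). This order is at least dim(E ∩ ker U_j).

Since 𝔖_r = (1⊗𝔖_{r−1})U_r, the operator 𝔖_r is a product of conjugates of U₂,…,U_r. Summing the bounds gives (3.3). ∎

**The summands we use.** Let Ω ⊂ X^r be a braid-stable set of tuples with product g. Assume:

(3.4)  every power of g that centralises a tuple in Ω is central in G and acts trivially on V^{⊗r}.

Let E(Ω) be the g-fixed part of the sum of the spaces V_{x₁}⊗⋯⊗V_{x_r} over Ω. It is a direct summand of V^{⊗r}.

By (3.4), E(Ω) is a direct sum of subspaces of dimension d^r indexed by Ω̄ = Ω/⟨g⟩. The braid group permutes these subspaces. By (3.2), (κδ_r)^r = 1 on E(Ω).

For x, y ∈ X, let m(x,y) be the length of the c₁-orbit of (x,y). Since c₁² is conjugation by xy, the element (xy)^{m(x,y)} commutes with x.

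**Proposition 3.2.** Suppose κ = −1. Let x, y, z ∈ X be such that the order of xyz is prime to |C_G(x)|. Then m(x,y) ≤ 9. If m(x,y) ≠ m(y,z), then also m(x,y) + m(y,z) ≤ 12.

*Proof.* Let Ω be the braid orbit of (x,y,z), and let g = xyz. No non-trivial power of g commutes with an element of X. So (3.4) holds, and c₁ and c₂ have cycles of lengths m(x,y) and m(y,z) respectively on Ω̄.

Let e = |Ω̄|. Let s be the number of cycles of c₁ on Ω̄, and ν the number of fixed points of δ₃.

On E = E(Ω) we have τ₃ = −1, so f(γ₃) = f(δ₃) = 0. By (3.3), dim(E ∩ ker 𝔖₃) ≤ 2f(−c₁). The subspaces ker(1+c₁) and ker(1+c₂) of E lie in ker 𝔖₃. They meet trivially because τ₃ = −1, so they span E ∩ ker 𝔖₃.

The map c₂c₁ carries the second subspace onto the first. So both have the same image in the cokernel of 1 + c₂c₁. Proposition 2.1 now gives

d³(e − ν)/3 ≤ f(−δ₃) ≤ f(−c₁) ≤ d³s.

On Ω̄, the permutations c₁, δ₃ and γ₃ = c₁δ₃ generate a transitive group, and δ₃³ = γ₃² = 1. By the Riemann–Hurwitz formula they have at most e+2 cycles in total:

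s + (e + 2ν)/3 + e/2 ≤ e + 2.

Together with s ≥ (e − ν)/3, this gives e + 2ν ≤ 12. The second assertion follows, since c₁ and c₂ are conjugate.

Suppose c₁ has a cycle of length at least 10. Then ν ≤ 1 and s ≥ 3, so e = 12. But then ν = 0 and s ≥ 4, which forces e ≥ 13. ∎

## 4. Passing to subgroups

A *subrack* is a subset Y of a group that is stable under conjugation by its own elements. If V is of finite type and Y ⊂ supp V is a subrack, then ⊕_{y∈Y} V_y is of finite type over ⟨Y⟩.

We use the following known facts about modules V of finite type.

**(F1)** [HV] Suppose G is non-abelian and generated by supp V, and V is not simple. Suppose there is no non-trivial decomposition V = V′⊕V″ with c² = id on V′⊗V″. Then every simple summand of V has dimension at most 4.

**(F2)** [AHV] Suppose supp V is one class generating G, and the solvable radical of G properly contains the hypercentre. Then G is solvable, |supp V| ≤ 7, and κ has order 2 or 3.

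**(F3)** [H] Suppose V is diagonal of rank two with q₁₁ = q₂₂ = κ. Then q₁₂q₂₁ ∈ {1, κ⁻¹}, or κ has order 2 or 3.

**(F4)** [AFGV1; AC, §2.1] Suppose G maps onto Alt(n)⟨σ⟩ ≤ Sym(n), where n is large and σ ≠ 1 is the image of an element of supp V. Then σ is a transposition, or a p-cycle with p prime and n ∈ {p, p+1}. Indeed, 3-cycles are of type C through Alt(4), all other classes are of type D, and both types pass to covers.

**(F5)** [A+] As a rack, supp V is not the class of transpositions in Sym(6).

A *component* is a subnormal quasisimple subgroup. We often use that a nilpotent group generated by one conjugacy class is cyclic.

**Lemma 4.1.** Let V be of finite type. Let Y ⊂ supp V be a subrack, and let O be an orbit of ⟨Y⟩ on Y with |O| > 4.

(a) O commutes with Y∖O. Hence O is a single class of ⟨O⟩.

(b) If |O| > 7 or ⟨O⟩ is not solvable, then the solvable radical of ⟨O⟩ is its hypercentre, and ⟨O⟩ has a component.

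*Proof.* (a) We may assume Y = supp V and G = ⟨Y⟩, and we induct on dim V. If V is simple, then O = Y.

Otherwise (F1) gives V = V′⊕V″ with c² = id on V′⊗V″, so the two supports commute. Say O ⊂ supp V′. Then O is an orbit of ⟨supp V′⟩, and induction applies.

(b) The first claim is (F2). The group ⟨O⟩ is not nilpotent, so its quotient by the hypercentre has a non-abelian simple subnormal subgroup. Perfect subgroups centralise the hypercentre, so this subgroup lifts to a component. ∎

Call a pair (Q,x) *admissible* if Q is the quotient of a finite group G by a hypercentral normal subgroup, and x is the image of an element in the support of a module of finite type over G. Admissibility passes to subgroups containing x and to central quotients.

**Lemma 4.2.** Let (Q,x) be admissible.

(a) If Q has no component and K = ⟨x^Q⟩, then |x^K| ≤ 7. The non-abelian composition factors of K have order at most 7!.

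(b) Suppose x normalises a solvable subgroup U, and A is an abelian quotient of U by an x-invariant subgroup. Then |[A,x,x]| ≤ 7.

(c) If V is of finite type over a solvable group mapping onto Sym(4), then at most one element of supp V lies over each transposition.

*Proof.* (a) The first claim follows from Lemma 4.1(b), applied to the class of a lift of x. It implies that K/Z(K) embeds in a product of copies of Sym(7).

(b) Apply (a) to U⟨x⟩. Here K contains [U,x], so the map u ↦ [u,x] takes at most 7 values on [U,x].

(c) Let Y consist of the elements of supp V over transpositions. Each orbit of ⟨Y⟩ on Y maps onto all six transpositions, so no two orbits commute. By Lemma 4.1 there is at most one orbit, and it has exactly six elements. ∎

**Lemma 4.3.** A non-central element x of a finite group is non-central in some solvable subgroup.

*Proof.* Take G minimal such that x ∈ G is non-central. Then M = C_G(x) contains every proper subgroup containing x. If M is normal, take ⟨Z(M), g⟩ with g ∉ M.

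Otherwise M is self-normalising. Let M^g ≠ M and u ∈ M ∩ M^g. Then C_G(u) contains x and x^g. If it were proper, then x^g ∈ M, whence M ≤ M^g. So u ∈ Z(G).

Thus G/Z(G) is a Frobenius group with complement M/Z(G). Its kernel K/Z(G) is nilpotent by Thompson's theorem. Take K⟨x⟩. ∎

Consequently, every automorphism of a non-trivial product of non-abelian simple groups normalises a non-trivial solvable subgroup.

**Lemma 4.4.** Let V be elementary and of finite type, with support x^G ≠ {x}. If n is the order of x modulo Z(G), then κ^{6n} = 1.

*Proof.* By Lemma 4.3, some subrack with at least two elements generates a solvable group. Take a minimal one, Y. If Y is a single class of ⟨Y⟩, then (F2) gives κ⁶ = 1.

Otherwise Y consists of two commuting elements. Common eigenvectors give a diagonal braiding with q₁₁ = q₂₂ = κ. The central element xⁿ acts on V by κⁿ, so (q₁₂q₂₁)ⁿ = κ^{2n}. Now apply (F3). ∎

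## 5. Classes with well distributed products

**Proposition 5.1.** Consider a sequence of groups G = D⟨x⟩, where D is a quasisimple normal subgroup not centralised by x, and |D| → ∞. Put X = x^G, and assume:

(i) There is a fixed η > 0 such that |χ(x)| ≤ χ(1)^{1−η} for all χ ∈ Irr G.

(ii) For each fixed j ≥ 2 and w ≥ 1, the proportion of (x₁,…,x_j) ∈ X^j for which (x₁⋯x_j)^w commutes with every x_i tends to 0.

Then for |D| large, no simple module with support X is of finite type.

*Proof.* Suppose V is such a module. Note that X generates G and that G′ = D.

*Step 1: equidistribution.* If χ ∈ Irr G and χ(x) ≠ 0, then χ restricts irreducibly to D, because x generates G/D. Each irreducible character of D has at most |G:D| extensions.

Liebeck and Shalev [LiS] proved that Σ_{1≠ψ∈Irr D} ψ(1)⁻² → 0. Fix an integer m ≥ 4/η. By (i) and the Frobenius formula, for every m′ ≥ m,

(5.1)  each element of x^{m′}D is the product of (1+o(1))|X|^{m′}/|D| tuples in X^{m′}.

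In particular, |X|^m ≥ |D|.

*Step 2: the summand.* Put r = 24m² and g = x^r. Choose a tuple in X^r with product g uniformly at random. By (5.1), its first r−m entries are asymptotically uniform and independent. The same holds for its last r−m entries.

Let n be the order of x modulo Z(G), and let μ be the least index of a proper subgroup of D. With S = D/Z(D), we have n ≤ |Aut S| ≤ |S|² ≤ μ^{2μ}.

A non-central power u of x does not centralise D. Split the last 2m entries into two blocks of length m. By (5.1), u commutes with both block products with probability O(μ⁻²). It suffices to test one u for each prime dividing n, and there are O(μ log μ) such primes. Hence:

(5.2)  with probability 1−o(1), no non-central power of x centralises the last 2m entries.

Let Ω be the set of tuples with product g that are centralised by no non-central power of g. It is braid-stable and contains almost all tuples with product g.

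If gⁱ is central, then n divides ri. So gⁱ acts on V^{⊗r} by κ^{r²i}, which equals 1 by Lemma 4.4. Thus (3.4) holds. Put E = E(Ω) and e = dim E.

*Step 3: the terms with j ≤ r−2m.* Suppose τ_j^w fixes the class of a tuple in Ω̄. Then some gⁱ centralises x_{j+1},…,x_r and acts on x₁,…,x_j as (x₁⋯x_j)^w does. By (5.2) and (ii), this has probability o(1) for each fixed w.

So τ_j has o(|Ω̄|) cycles on Ω̄. Therefore f(γ_j) ≤ f(τ_j) = o(e).

*Step 4: the terms with j > r−2m.* Let (β,b) be (δ_j, j) or (γ_j, j−1). Call a tuple *exceptional* if some βⁱ with 0 < i < b preserves its orbit under τ_j and conjugation by g. We may take i to divide b, so i ≤ j/2.

By (3.1), an exceptional tuple satisfies x_s = ux_{s+i}u⁻¹ for some u ∈ G and all 2 ≤ s ≤ j−i. So at least r/4 entries are determined by the other entries, by i, and by uZ(G). Since |G/Z(G)| ≤ |D|³, the proportion of exceptional tuples is O(|D|⁴|X|^{−r/4}) = o(1).

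The operator β has order dividing b on the fixed space of τ_j in E. By the preceding count, βⁱ has trace o(e) on that space for 0 < i < b. Averaging traces gives

f(δ_j) = f(τ_j)/j + o(e),  f(γ_j) = f(τ_j)/(j−1) + o(e).

The same argument applied to κδ_r on E gives f(κδ_r) = e/r + o(e).

*Step 5: the contradiction.* Divide (3.3) by e and pass to the limit:

1/r ≤ Σ_{j=r−2m+1}^r (r−j+1)/(j(j−1)) ≤ 4m²/(r−2m)² ≤ 16m²/r² = 2/(3r).

This is absurd. ∎

Suppose (S⟨x⟩, x) is admissible, where S is non-abelian simple and 1 ≠ x ∈ Aut S. The perfect residual D of the covering group is quasisimple. Replacing the covering group by D⟨x̃⟩, where x̃ is the lift of x, puts us in the setting of Proposition 5.1. It suffices to check (ii) in S⟨x⟩.

When the centraliser of x is small, two observations help. First, summing |χ(x̃)|² over the |G:D| extensions of a character of D gives

(5.3)  |χ(x̃)|² ≤ |C_D(x̃)| ≤ |Z(D)|·|C_S(x)|.

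Second, we use a theorem of Larsen and Shalev [LaS]:

(5.4)  For each w ≥ 1 there is ε > 0 such that, in an almost simple group Q with large socle S, every element has at most |Q|·|S|^{−ε} w-th roots.

Condition on x₁,…,x_{j−1}. The product x₁⋯x_j is then uniform on a set of size |S|/|C_S(x)|. By (5.4), its w-th power centralises x₁ with probability at most |C_S(x)|²|Out S|²|S|^{−ε}. Hence:

(5.5)  if |C_S(x)| = |S|^{o(1)}, then (ii) holds.

## 6. Proof of Theorem A

**Proposition 6.1.** There are only finitely many admissible pairs (S^k⟨x⟩, x) in which S is non-abelian simple and 1 ≠ x ∈ Aut(S^k) permutes the factors transitively.

*Proof.* Let α be the automorphism that x^k induces on the first factor. Let A be an abelian quotient of a solvable subgroup of S, where both the subgroup and the kernel are α-invariant. Write A additively.

For k ≥ 3, the map (x−1)² is injective on the first k−2 coordinates of A^k. For k = 2, it sends (a,0) to (a+αa, −2a). So Lemma 4.2(b) gives

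(6.1)  if k ≥ 2, then |A|^{k−2} ≤ 7 and |2A| ≤ 7.

By Lemma 4.3 we can choose A ≠ 0, so k ≤ 4. It remains to rule out a sequence with |S| → ∞. We pass to subsequences freely.

**Case 1: alternating groups.** The permutation α has either a long cycle or many cycles of equal length. In both cases it centralises a large cyclic subgroup of S. So k = 1 by (6.1), and (F4) leaves transpositions and p-cycles.

For transpositions, Lemma 4.2(c) shows that the lifted class maps bijectively onto the transpositions. Restricting to Sym(6) contradicts (F5).

For p-cycles, pass to Alt(p). Non-linear characters of its covers have degree at least p−1, and (5.3) gives |χ(x̃)|² ≤ 2p. So (i) holds, (5.5) gives (ii), and Proposition 5.1 is a contradiction.

**Set-up for groups of Lie type.** Write S = O^{p′}(𝐇^F), where 𝐇 is simple and adjoint of rank ℓ. Let q be the modulus of the eigenvalues of F on a character lattice.

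By [GLS, §2.5], α extends to a bijective endomorphism of 𝐇 commuting with F. The group Γ generated by this extension and F has the form ⟨ϑ⟩×⟨F₀⟩. Here ϑ is an algebraic automorphism, and F₀ is a Steinberg endomorphism with parameter q^{1/b} for some integer b ≥ 1.

Let 𝐏 be a minimal Γ-stable parabolic subgroup, possibly 𝐇 itself, and let 𝐋 = 𝐏/R_u(𝐏). By the Borel–Tits theorem, 𝐋 has no non-trivial Γ-fixed unipotent element. So (𝐋^ϑ)° is a torus.

By [St], ϑ stabilises a Borel subgroup of 𝐋. It has finitely many fixed points on the unipotent radical of that subgroup, so u ↦ u⁻¹ϑ(u) is surjective there. Hence ϑ also stabilises a maximal torus of the Borel subgroup, that is, ϑ is quasi-semisimple. Therefore 𝐓 = C_𝐋((𝐋^ϑ)°) is a Γ-stable maximal torus [DM, Theorem 1.8].

Intersect the preimage of 𝐓 in 𝐏 with S. This is an α-invariant solvable subgroup. Its image A in 𝐓^F is generated by ℓ elements and satisfies

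(6.2)  |A| ≥ (q−1)^ℓ/(ℓ+1).

If 𝐏 = 𝐇, then 𝐇^ϑ has at most ℓ+1 connected components, by Steinberg's connectedness theorem [St]. In that case

(6.3)  |C_S(α)| ≤ (ℓ+1)(q+1)^ℓ.

**Case 2: ℓ is fixed and q → ∞.** By (6.1) and (6.2), k = 1.

Suppose first that α ∉ 𝐇^F. Either b ≥ 2, or ϑ is not inner and so acts non-trivially on 𝐓. In both cases |𝐓^Γ| = O(q^{ℓ−1/2}). So |[A,α]| is at least a constant times √q.

The order o of α on A is O(log q), being bounded by |Out S| times the order of the Weyl group. The kernel of α−1 on [A,α] is killed by o, so it has order at most o^ℓ. Thus |[A,α,α]| → ∞, contradicting Lemma 4.2(b).

So x ∈ 𝐇^F. We verify the hypotheses of Proposition 5.1.

For (i), Gluck's bound [Gl] gives |χ(y)|/χ(1) = O(q^{−1/2}) for non-linear χ and y ∈ D∖Z(D). Now |χ(x̃)|²/χ(1) is the average of χ([x̃,a]) over a ∈ G. This commutator lies in Z(D) with probability 1/|x^S| = O(1/q). So |χ(x̃)|/χ(1) = O(q^{−1/4}). Since χ(1) ≤ q^{O(1)} whenever χ(x̃) ≠ 0, hypothesis (i) follows.

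For (ii), we first show that the condition defines a proper closed subset of the irreducible variety (x^𝐇)^j. The element x fixes some chamber of the building but not every chamber. By gallery connectedness, it lies in a parabolic subgroup of semisimple rank one and has non-trivial image in the quotient PGL₂. So it suffices to work in PGL₂.

There, choose x₁,…,x_{j−1} with product a ≠ 1. After lifting to SL₂, the trace of ay is non-constant as y ranges over the class. So for y in a non-empty open subset, (ay)^w is semisimple of order greater than 2, and y does not commute with x₁. The centraliser of (ay)^w is then a torus, which cannot contain both x₁ and y.

We now use the Larsen–Pink inequality [LP, §4]. For Z in a constructible family of subvarieties of 𝐇^j, it gives |Z ∩ (𝐇^F)^j| = O(q^{dim Z}). Applied to C_𝐇(x), it shows that |x^S| is at least a constant times q^{dim x^𝐇}. Applied to the closure of the subset above, it then gives (ii).

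**Case 3: ℓ → ∞ and 𝐏 = 𝐇.** By (6.3), |C_S(α)| = |S|^{o(1)}.

Suppose k = 1. Non-linear characters have degree at least (q^ℓ−1)/2 by [LSe]. So (5.3) and (6.3) give (i) with η = 1/10, and (5.5) gives (ii). This contradicts Proposition 5.1.

Suppose k ≥ 2. If q ≥ 4, then (6.2) gives |2A| ≥ (3/2)^ℓ/(ℓ+1), contradicting (6.1). If q ≤ 3, then Out S is bounded. Applying (6.1) to ⟨α⟩ ∩ S shows that α has bounded order. By (5.4), |C_S(α)| is then at least a fixed positive power of |S|, a contradiction.

**Case 4: ℓ → ∞ and 𝐏 ≠ 𝐇.** Now S is classical, with natural module M. We use the symplectic model for type B in characteristic 2.

Let P be any α-stable proper parabolic subgroup of S. Since F*(P) = O_p(P), the group P^k⟨x⟩ has no component. A component of a group either lies in a given normal subgroup or centralises it. So by Lemma 4.2(a), x centralises every large component of P^k/O_p(P^k).

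If P is maximal among α-stable parabolic subgroups, a large component exists. This forces k = 1. It also rules out a non-trivial field automorphism and, in type A, a duality. So x is induced by a linear map on M.

This map stabilises a proper non-zero totally singular subspace J. In the linear case we regard all subspaces as totally singular and put J^⊥ = M. For every such J, the map x is scalar on whichever of J and J^⊥/J has large dimension.

We claim that x has a single eigenvalue. Let P be the stabiliser of J.

- If J^⊥ ≠ J, then O_p(P) has the quotient Hom(J^⊥/J, J). As an ⟨x⟩-module, this is a sum of many copies of one module. By Lemma 4.2(b), (x−1)² vanishes on it. So x has a single eigenvalue on J^⊥, and hence on M.
- If J^⊥ = J, then x is scalar on both J and M/J. It acts on the large abelian group O_p(P) by the ratio of these scalars. By Lemma 4.2(b), the ratio is 1.

After scaling, x is unipotent, so it fixes a singular line. For every fixed singular line J, we have (x−1)J^⊥ ⊂ J. Thus x−1 has rank at most 2.

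Choose distinct fixed singular lines J₁ and J₂ outside (x−1)M. Then x is trivial on J₁^⊥ + J₂^⊥ = M, a contradiction. ∎

**Proof of Theorem A.** Let X = supp V. The group G/Z(G) embeds in Sym(X), and V_x is irreducible over C_G(x). So it suffices to bound |X|, and we may assume |X| > 7.

Let Q be the quotient of G by its hypercentre. By Lemma 4.1(b), Q has trivial solvable radical. The order of the nilpotent residual of G is bounded in terms of |Q| [KOS], and X lies in one coset of this residual. So it suffices to bound |Q|. From now on, x denotes the image in Q of an element of X.

The group Q acts faithfully on its socle S₁×⋯×S_t. Each factor is acted on non-trivially by some conjugate of x. By Proposition 6.1, the |S_i| are bounded. It remains to bound t.

*Claim: x acts non-trivially on only one ⟨x⟩-orbit of factors.* Suppose it acts non-trivially on the products N₁ and N₂ of two orbits. By Lemma 4.3, x normalises but does not centralise some solvable U ≤ N₂.

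Let Y be the class of the lift of x in the preimage of (N₁×U)⟨x⟩. Every orbit of ⟨Y⟩ on Y has more than four elements and generates a group whose image contains N₁. So no two orbits commute. By Lemma 4.1, Y is a single orbit, and the solvable radical of ⟨Y⟩ is hypercentral.

It follows that N₁[U,x]⟨x⟩/N₁ is nilpotent and generated by the class of x. That class is therefore a single point. So [U,x] ≤ N₁ ∩ N₂ = 1, a contradiction. This proves the claim.

If x normalises every factor, the claim gives t = 1. Otherwise Q is transitive on the factors, and x acts as a cycle of length at most 4, centralising all the other factors.

Suppose t is large. Choose a system of more than one block on which Q acts primitively. The element x moves a block, so blocks have at most two elements. By Jordan's theorem on minimal degrees, the action on blocks contains the alternating group. By (F4), x acts on the blocks as a transposition, say (1 2).

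Let M_i be the product of the factors in block i. Choose conjugates y₃ and y₄ of x over (2 3) and (2 4). Put x₂ = x and x_i = y_i x y_i⁻¹ for i = 3, 4. The y_i centralise M₁, so all the x_i² induce the same automorphism β of M₁.

Let U be a non-trivial β-invariant solvable subgroup of M₁. Identify M_i with M₁ through x_i. This embeds ⟨U, x₂, x₃, x₄⟩ in the solvable group U⟨β⟩ ≀ Sym(4).

For 1 ≠ u ∈ U, the elements x and uxu⁻¹ are distinct and lie over the same transposition. This contradicts Lemma 4.2(c). So t is bounded. ∎

## 7. Proof of Theorem C

By [AFGV1, Lemma 1.4], it suffices to show that no simple module V over a non-abelian simple group S is of finite type. Suppose V is of finite type, with support X = x^S. Then x ≠ 1, since κ ≠ 1.

By [AC], we need only treat the groups listed after Theorem C. In particular we may omit PSU₄(2) ≅ PSp₄(3). We use three further known facts.

**(F6)** [AFGV2, §1] If x is real, or is conjugate to some x^j with x^{j²} ≠ x, then κ = −1. In particular, x has even order.

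**(F7)** [AFGV2, §1] The element x is not an involution in a subgroup Alt(4).

**(F8)** [ACG] If S is a Chevalley or Steinberg group not isomorphic to PSL₃(2), then x is semisimple.

If xy has order prime to |C_S(x)|, then that order divides m(x,y). So Proposition 3.2 gives:

(7.1)  If κ = −1, there are no h ∈ XX and g ∈ hX such that |h| ≥ 10 and both |h| and |g| are prime to |C_S(x)|.

### 7.1. Sporadic groups

The classes left open are listed in [AFGV2, Table 1]. All satisfy the hypothesis of (F6). Choose a self-centralising element h of prime order as in the table below. This prime does not divide |C_S(x)|.

The number d₀ is a lower bound for the degrees of the non-trivial irreducible characters that do not vanish at h [Atlas]. For the Baby Monster, the character of degree 4371 = 93·47 vanishes at h.

| S | order of C_S(x) | order of h | d₀ |
|---|---|---|---|
| Fi₂₂ | 22 | 13 | 78 |
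| Baby Monster | at most 2048 | 47 | 96255 |
| Monster | at most 184 | 71 | 196883 |

For y = x and for y = h, column orthogonality and Cauchy–Schwarz give

Σ_{χ≠1} |χ(x)χ(y)χ(h)|/χ(1) ≤ ((|C_S(x)|−1)(|C_S(y)|−1)(|C_S(h)|−1))^{1/2}/d₀ < 1.

By the Frobenius formula, h ∈ XX and h ∈ h^S X. This contradicts (7.1).

### 7.2. PSL₂(q) with q ≡ 3 mod 4

Unipotent elements are excluded by (F8), or by (F6) when q = 7. Semisimple elements are real. By (F6) and (F7), κ = −1 and x has even order greater than 2. So |C_S(x)| = (q+1)/2, and x lifts to a matrix of trace a ≠ 0.

Every triple in 𝔽_q³ has the form (tr u, tr v, tr uv) with u, v ∈ SL₂(q) [Ma].

- For q ≥ 23, this gives h ∈ XX of order (q−1)/2.
- For q = 11 and q = 19, the triple (a, a, −2) gives h ∈ XX of order q.

In both cases it also gives g ∈ hX of order (q−1)/2, since X is stable under PGL₂(q). This contradicts (7.1).

For q = 7, X is the class of elements of order 4. Writing matrices by rows, take

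x = (2 5; 3 1),  y = (0 6; 1 3),  z = (0 3; 2 3).

The products xy, yz and xyz have traces 5, 3 and 1. Their orders in S are 7, 4 and 3. So 7 divides m(x,y), and m(y,z) = 8. This contradicts Proposition 3.2.

### 7.3. Steinberg groups

Here x is semisimple. The root system is simply laced. Let W be its Weyl group and 𝗁 its Coxeter number.

**Step 1: x lies in no proper parabolic subgroup.** Suppose x ∈ P = UL, with x in a maximal torus of the Levi subgroup L. Let N be the number of roots of U that are non-trivial on x. Then |x^U| = q^N.

Choose a root β with β(x) ≠ 1, taking it in L if possible. It lies in 𝗁−2 subsystems of type A₂. Each contains another pair of opposite roots that are non-trivial on x.

If β is not a root of L, this gives N ≥ 𝗁−1. If β lies in a simple factor of L with Coxeter number 𝗁′, it gives N ≥ 𝗁−𝗁′. Since L is stable under the diagram symmetry, N ≥ 2 in both cases.

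Let K = ⟨x^P⟩. Coprime action gives y^U = y^{[U,y]} ⊂ y^K for y ∈ x^P. By Lemma 4.2(a), |x^K| ≤ 7. So q = N = 2 and x^K = x^U. Hence KU/U is abelian.

Since N = 2, the element x is non-central on a Levi factor SU_{n−2}(2) of PSU_n(2) with n ≥ 5, or on a Levi factor Ω⁻_{2n−2}(2) of Ω⁻_{2n}(2). But an abelian normal subgroup of L centralises this factor. This is clear when the factor is quasisimple. For SU₃(2), it follows from its primitivity on the natural module. We have a contradiction.

So x is regular, and its maximal torus 𝐓 is anisotropic.

**Step 2: κ = −1.** In types ³D₄ and ²D_n with n even, −1 ∈ W. So x is real and (F6) applies.

In the other types, F acts on 𝐓 by t ↦ w(t)^{−q}, where w ∈ W has no eigenvalue −1. Thus x is conjugate in S to x^{−q}. By (F6), it suffices to exclude the case x^{q²−1} = 1.

In that case w² lies in the stabiliser W_x. Since x is regular, W_x is conjugate into the subgroup of W preserving the extended Dynkin diagram. That subgroup has order 3, 4 or n in types E₆, D_n or A_{n−1} respectively.

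- In type ²E₆, w² fixes a subsystem A₂ pointwise. So does w, since w+1 is invertible.
- In type ²D_n with n odd, the torus of SO⁻_{2n}(q) is a product of cyclic groups of orders q^{n_i}+1. A lift of x has (q²−1)-th power ±1. This forces all n_i = 1, by regularity, or all n_i even. Since n is odd, w = 1.
- In PSU_n(q), w has odd order, so w ∈ W_x. Hence it has s cycles of the same odd length d. If s = 1, a lift of x has eigenvalues λζⁱ, where ζ = λ^{q+1} has order n and n divides q+1. The determinant gives λⁿ = 1, so ζ = 1, which is absurd. Hence s ≥ 2.

Put d = 1 in the first two cases. In every case, some root has a w-orbit consisting of d orthogonal roots. So 𝐓^F normalises a subgroup L of type A₁(q^d).

Let R be the orbit of x under W^F = C_W(w). It lies in X. In the first two cases |R| > 2. In the unitary case |R| ≥ d^{s−1}(s−1)!, and |R| > 2 unless x = diag(1, ω, ω²) in PSU₃(q), where ω has order 3. That element is real of odd order, so (F6) excludes it.

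By regularity, each L-class meets R in at most two points. So the subrack R^L contains at least two L-classes, and these are stable under ⟨R^L⟩. If q^d ≥ 4, then L is quasisimple. The classes are then non-commuting orbits with more than four elements, contradicting Lemma 4.1(a).

Suppose q^d ≤ 3. A regular element has order at least 𝗁, which leaves PSU₃(3) and PSU₄(3) with w = 1. In PSU₄(3), four distinct fourth roots of unity have product −1, so no such x exists.

In PSU₃(3), x = diag(1, i, −i). Let SU₂(3) act on the first two coordinates. The classes of x and diag(1, −i, i) under this subgroup are non-commuting orbits of size 6. This again contradicts Lemma 4.1(a).

So κ = −1, x has even order, and q is odd. This also excludes PSU₃(q) and PSU₄(3), whose remaining anisotropic tori have odd order in S.

**Step 3: applying (7.1).** Gow [Go] proved that the product of two regular semisimple classes of S contains every non-trivial semisimple element. So it suffices to find a regular semisimple h whose order is at least 10 and prime to |C_S(x)|. Then h ∈ XX and h ∈ h^S X, contradicting (7.1).

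Write r_j for a primitive prime divisor of q^j−1. Recall that r_j ≡ 1 mod j.

- For ³D₄(q) and ²E₆(q), take h of order r₁₂ and r₁₈ respectively. For PSU_n(q) with n ≥ 5 odd, and for PΩ⁻_{2n}(q) with n even, take h of order r_{2n}. In these cases every element of that order has a torus of odd order as its centraliser. So none commutes with x.
- For PΩ⁻_{2n}(q) with n ≥ 5 odd, elements of orders r_{2n} and r_{2n−2} are regular. No maximal torus has order divisible by both primes, so one of them works.
- For PSU_n(q) with n even, let M be the part of qⁿ−1 formed by the primes modulo which −q has order n. Take h of order M in the cyclic torus of order (qⁿ−1)/(q+1) of SU_n(q). It is regular. These primes exceed n and divide no q^a+1 with a odd, so they do not divide |C_S(x)|. For n ≥ 8 they are at least 11. For n = 6, M = (q²+q+1)/gcd(3, q−1) ≥ 13. For n = 4, M = (q²+1)/2 ≥ 13.

This proves Theorem C. ∎

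## References

[A+] N. Andruskiewitsch, I. Angiono, I. Heckenberger, S. Lentner, C. Reiher, L. Vendramin, *Higher Fomin–Kirillov algebras are infinite-dimensional*, arXiv:2610.10144.

[AC] N. Andruskiewitsch, G. Carnovale, *Hopf algebras over Chevalley groups*, arXiv:2603.12428.

[ACG] N. Andruskiewitsch, G. Carnovale, G. A. García, *Finite-dimensional pointed Hopf algebras over finite simple groups of Lie type V*, arXiv:1812.11566.

[AFGV1] N. Andruskiewitsch, F. Fantino, M. Graña, L. Vendramin, *Finite-dimensional pointed Hopf algebras with alternating groups are trivial*, Ann. Mat. Pura Appl. 190 (2011).

[AFGV2] The same authors, *Pointed Hopf algebras over the sporadic simple groups*, J. Algebra 325 (2011).

[AHV] N. Andruskiewitsch, I. Heckenberger, L. Vendramin, *Pointed Hopf algebras of odd dimension and Nichols algebras over solvable groups*, arXiv:2411.02304.

[Atlas] J. Conway et al., *Atlas of Finite Groups*, Oxford, 1985.

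[CC] G. Carnovale, M. Costantini, *Finite-dimensional pointed Hopf algebras over finite simple groups of Lie type VI. Suzuki and Ree groups*, arXiv:1906.11685.

[DKKT] G. Duchamp, A. Klyachko, D. Krob, J.-Y. Thibon, *Noncommutative symmetric functions III*, Discrete Math. Theor. Comput. Sci. 1 (1997).

[DM] F. Digne, J. Michel, *Groupes réductifs non connexes*, Ann. Sci. École Norm. Sup. 27 (1994).

[Gl] D. Gluck, *Character value estimates for non-semisimple elements*, J. Algebra 155 (1993).

[GLS] D. Gorenstein, R. Lyons, R. Solomon, *The Classification of the Finite Simple Groups, Number 3*, AMS, 1998.

[Go] R. Gow, *Commutators in finite simple groups of Lie type*, Bull. London Math. Soc. 32 (2000).

[H] I. Heckenberger, *Classification of arithmetic root systems*, Adv. Math. 220 (2009).

[HLV] I. Heckenberger, A. Lochmann, L. Vendramin, *Nichols algebras with many cubic relations*, arXiv:1212.4330.

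[HMV] I. Heckenberger, E. Meir, L. Vendramin, *Finite-dimensional Nichols algebras of simple Yetter–Drinfeld modules (over groups) of prime dimension*, arXiv:2306.02989.

[HS] I. Heckenberger, H.-J. Schneider, *Hopf Algebras and Root Systems*, AMS, 2020.

[HV] I. Heckenberger, L. Vendramin, *The classification of Nichols algebras over groups with finite root system of rank two*, arXiv:1311.2881; *A classification of Nichols algebras of semi-simple Yetter–Drinfeld modules over non-abelian groups*, arXiv:1412.0857.

[KOS] L. Kurdachenko, J. Otal, I. Subbotin, *On a generalization of Baer theorem*, Proc. Amer. Math. Soc. 141 (2013).

[LaS] M. Larsen, A. Shalev, *Words, Hausdorff dimension and randomly free groups*, Math. Ann. 371 (2018).

[LiS] M. Liebeck, A. Shalev, *Fuchsian groups, finite simple groups and representation varieties*, Invent. Math. 159 (2005).

[LL] S. Lentner, A. Lochmann, *Factorization of graded traces on Nichols algebras*, arXiv:1403.4287.

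[LP] M. Larsen, R. Pink, *Finite subgroups of algebraic groups*, J. Amer. Math. Soc. 24 (2011).

[LR] R. Larson, D. Radford, *Finite dimensional cosemisimple Hopf algebras in characteristic 0 are semisimple*, J. Algebra 117 (1988).

[LSe] V. Landazuri, G. Seitz, *On the minimal degrees of projective representations of the finite Chevalley groups*, J. Algebra 32 (1974).

[Ma] A. M. Macbeath, *Generators of the linear fractional groups*, Proc. Sympos. Pure Math. 12 (1969).

[St] R. Steinberg, *Endomorphisms of linear algebraic groups*, Mem. Amer. Math. Soc. 80 (1968).
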